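\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Infinite-order unbinding of (2+1)D solid-on-solid surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $m\ge2$ non-crossing $(2+1)$D SOS surfaces with a reward $\lambda$ for each contact between consecutive surfaces. At every temperature at which a single surface is smooth, we show that the whole stack unbinds at $\lambda_w=-\log(1-e^{-4\beta})$, regardless of $m$, and that the transition is of infinite order. At $\lambda_w+u$ the free energy is of order $ue^{-4\beta b/u}$, where $b=1/(e^{4\beta}-1)$, and every gap is $b/u+O(1)$. For two surfaces of unequal tensions, the critical exponent takes every value in $(3,\infty)$.
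\end{abstract}

\maketitle

\section{Introduction}

Consider $m\geq 2$ Solid-On-Solid (SOS) surfaces over $\Lambda_n=\{1,\ldots,n\}^2$ that may touch but not cross, and that collect a reward $\lambda$ wherever two consecutive ones touch. Their law is
\begin{equation}\label{eq:stack}
\P(\phi)=\frac1{Z_{m,n}}\exp\Big(-\beta\sum_{i=1}^mH(\phi^i)+\lambda N(\phi)\Big)\,,\qquad \phi^1\le\ldots\le\phi^m:\Lambda_n\to\Z\,.
\end{equation}
Here $H(\varphi)=\sum_{x\sim y}|\varphi_x-\varphi_y|$, all heights are $0$ outside $\Lambda_n$, and $N(\phi)$ counts the pairs $(x,i)$ with $x\in\Lambda_n$ and $\phi^i_x=\phi^{i+1}_x$. Let $\cZ_n$ be the partition function of one unconstrained surface. The excess free energy
\[F_m(\lambda)=\lim_{n\to\infty}n^{-2}\log(Z_{m,n}/\cZ_n^m)\]
exists by supermultiplicativity. This is the SOS model of \emph{interfacial wetting}: the surfaces separate $m+1$ coexisting phases. The identity $F_m=0$ is Antonov's rule, which says that the tension between the two extreme phases is the sum of the intermediate tensions. When $F_m>0$, surfaces bind to each other.

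If the lower of two surfaces is replaced by a rigid wall, the picture is well developed. Chalker~\cite{Chalker} proved that there is a transition, at a point no smaller than
\[\lambda_w=-\log(1-e^{-4\beta})\,.\]
For large $\beta$, Lacoin~\cite{Lacoin1,Lacoin2} showed that it occurs exactly at $\lambda_w$, and that at $\lambda_w+u$ the free energy is of order $u^3$ and the height is of order $\log(1/u)$. The height for $\lambda<\lambda_w$ was found by Feldheim and Yang~\cite{FY}, and the height at $\lambda_w$ by Chen, Gheissari and Lubetzky~\cite{CGL}. Disordered rewards were recently treated in~\cite{Choi}.

Much less is known when all the surfaces fluctuate. Their mutual repulsion, in the absence of attraction, is studied in~\cite{BEF,BG,AGP}, and the works~\cite{BL,DGO} concern spin models in which the intermediate phase always wets. What is known about the transition itself comes from physics. For lines in the plane it can be computed~\cite{HSF,BS}, and its location does not depend on the number of lines. The same independence was seen in simulations of membranes~\cite{NL}. Mean-field theories with two competing decay lengths predict non-universal exponents~\cite{AH} and even transitions of infinite order~\cite{KIW}. For mutually attracting surfaces in three dimensions, we know of no rigorous determination of either the location or the order of the transition, at any temperature.

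We determine both, throughout the smooth phase. Let $\pi_\Lambda$ be the law of one unconstrained SOS surface on $\Lambda$ with zero boundary conditions, and let $o$ be the origin. Call $\beta$ \emph{smooth} if $\sup_\Lambda\pi_\Lambda(\varphi_o^2)<\infty$. This holds for large $\beta$~\cite{BW} and fails for small $\beta$~\cite{FS}. For smooth $\beta$ the limit $\pi=\lim_\Lambda\pi_\Lambda$ exists~\cite{Lammers}. Throughout,
\[q=e^{-4\beta}\,,\qquad b=\frac q{1-q}\,,\qquad u=\lambda-\lambda_w\,,\qquad \epsilon=e^u-1\,.\]

\begin{theorem}\label{thm:main}
Let $\beta$ be smooth and $m\ge2$. Then $F_m(\lambda)=0$ if and only if $\lambda\le\lambda_w$. There are constants $a_*>0$ and $c_*$, depending only on $\beta$, such that as $u\downarrow0$,
\[F_m(\lambda_w+u)=(1+o(1))\,(m-1)\,a_*u\,\max_{h\in\Z}\Big(h-\frac bu-c_*\Big)e^{-4\beta h}\,.\]
In particular, $F_m(\lambda_w+u)\asymp u\,e^{-4\beta b/u}$.
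\end{theorem}

All the gaps open together, and they grow like $1/u$ rather than $\log(1/u)$.

\begin{theorem}\label{thm:gaps}
Let $\beta$ be smooth, let $m\ge2$, and let $x$ be a uniformly chosen site of $\Lambda_n$. There is a function $n_0(u)$ such that, as $u\downarrow0$ with $n\ge n_0(u)$, the vector $(\phi^{i+1}_x-\phi^i_x-b/u)_{i<m}$ is tight. If in addition $b/u+b+c_*$ stays bounded away from $\Z$, then with $h_u^*=\lceil b/u+b+c_*\rceil$,
\[(\phi^{i+1}_x-\phi^i_x-h^*_u)_{i<m}\Longrightarrow(\xi^{i+1}_o-\xi^i_o)_{i<m}\,,\]
where $\xi^1,\ldots,\xi^m$ are independent samples of $\pi$.
\end{theorem}

The essential singularity is the endpoint of a continuum of critical exponents. Take $m=2$, let one surface have parameter $\beta'>\beta$, and normalize the free energy $F_{\beta,\beta'}$ by the two free partition functions. We keep $\lambda_w=-\log(1-e^{-4\beta})$.

\begin{theorem}\label{thm:unequal}
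Let $\beta<\beta'$ be smooth. Then $F_{\beta,\beta'}(\lambda)=0$ if and only if $\lambda\le\lambda_w$. If $\beta'<\frac32\beta$, then as $u\downarrow0$,
\[F_{\beta,\beta'}(\lambda_w+u)\asymp u^{\beta'/(\beta'-\beta)}\,.\]
\end{theorem}

\begin{remark}
Over $\Z^d$ with $d\ge3$, we locate the transition and find the order of $F_m$ at \emph{every} temperature (Theorem~\ref{thm:highd}). Over $\Z^2$, the bound $F_m(\lambda_w+u)\le Cue^{-4\beta b/u}$ holds for all $\beta$, but we prove no matching lower bound in the rough phase. We also do not identify the exponent when $\beta'\ge\frac32\beta$.
\end{remark}

To see where $b/u$ comes from, recall the mechanism behind~\cite{CGL}, which goes back to~\cite{Chalker,Lacoin1,FY}. The reward $e^{\lambda_w}=\sum_{j\ge0}q^j$ is exactly the weight of all the ways in which a one-site spike could continue through the wall. At $\lambda_w$ such spikes therefore neither attract nor repel, and the behavior is decided by the next cheapest defect. Above a wall at distance $h$, that defect is a two-site spike, of weight about $q^{3h/2}$.

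Now take two flat surfaces at distance $h$. A spike from each can meet in $h+1$ ways, each of weight $q^h$, and can overlap by $j$ in about $h+j+1$ ways. The net gain per site is roughly
\begin{equation}\label{eq:heuristic}
e^\lambda(h+1)q^h-\sum_{j\ge0}(h+j+1)q^{h+j}=\frac{q^h}{1-q}\big((h+1)\epsilon-b\big)\,.
\end{equation}
The cancellation at $\lambda_w$ removes the term of order $hq^h$, but it leaves a repulsion of order $q^h$, which is far larger than the effect of two-site spikes. Attraction wins only once $h\gtrsim b/u$. Our proofs turn \eqref{eq:heuristic} into an inequality valid for arbitrary neighboring heights, so no low temperature expansion is needed.

\medskip
We end this section with the tools used in both bounds. The constants $C,c>0$ depend only on the inverse temperatures and on $m$. Besides the FKG and Griffiths inequalities, we use two results on a single surface over $\Z^2$.
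\begin{enumerate}
\item[(L)] (Lammers~\cite{Lammers}, sharpness theorem.) If $\beta$ is smooth, then $\pi_\Lambda\to\pi$ locally as $\Lambda\uparrow\Z^2$. The Gibbs measure $\pi$ is ergodic and extremal, and $\pi(\sgn\varphi_x\sgn\varphi_y)\le e^{-c|x-y|}$ for all large $|x-y|$.
\item[(S)] (Sheffield~\cite[Chapters 6 and 9]{Sheffield}.) There is at most one ergodic gradient Gibbs measure with integrable gradients and slope zero.
\end{enumerate}

The relaxation of the floor in~\cite{FY,CGL} recovers the surface as $\max\{0,\varphi\}$. For a stack we use running maxima. Given arbitrary height functions $\varphi^1,\ldots,\varphi^m$, set
\[\bar\varphi^i=\max_{j\le i}\varphi^j\,,\qquad g^i=\bar\varphi^i-\varphi^i\,,\]
and for an edge $e=xy$ write $\varphi_e=\max\{\varphi_x,\varphi_y\}$.

\begin{observation}\label{obs:relax}
For any ordered boundary conditions,
\begin{equation}\label{eq:relax}
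\frac{Z_{m,n}}{\cZ_n^m}=\E\exp\Big(uN(\bar\varphi)-2\beta\sum_{i,e}(\bar\varphi^i_e-\varphi^i_e)\Big)\,,
\end{equation}
where the $\varphi^i$ are independent unconstrained surfaces with these (constant) boundary conditions.
\end{observation}

\begin{proof}
At each site, $\varphi\mapsto(\bar\varphi,g)$ is a bijection onto pairs made of an ordered tuple and of integers $g^i\ge0$ that vanish unless $\bar\varphi^i=\bar\varphi^{i-1}$. Writing each reward as $e^\lambda=e^u\sum_{g\ge0}q^g$ gives
\begin{equation}\label{eq:relax2}
Z_{m,n}=\sum_\varphi e^{-\beta\sum_iH(\bar\varphi^i)+uN(\bar\varphi)}\,q^{\sum_{i,x}g^i_x}\,.
\end{equation}
Since $|\varphi_x-\varphi_y|=2\varphi_e-\varphi_x-\varphi_y$, we have $H(\bar\varphi^i)+4\sum_xg^i_x=H(\varphi^i)+2\sum_e(\bar\varphi_e^i-\varphi_e^i)$.
\end{proof}

In particular, $F_m\le0$ for $\lambda\le\lambda_w$. Giving surface $i$ the boundary condition $ih$ changes $\log Z_{m,n}$ by $O(nh)$, and so does not affect $F_m$. For smooth $\beta$, applying Jensen's inequality to \eqref{eq:relax} and letting $h\to\infty$ shows that $F_m\ge0$ for all $\lambda$.

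The next observation splits a height into a center and a spike. Let $\ell(j)=\frac{1-q}{1+q}q^{|j|}$.

\begin{observation}\label{obs:center}
Given its neighbors, the height of an unconstrained surface at a site has the law of $\zeta+L$. Here $L\sim\ell$ is independent of $\zeta$ and of the neighbors, and $\zeta$ lies between the lowest and the highest neighbor. We call $\zeta$ the \emph{center}.
\end{observation}

\begin{proof}
The conditional law $w$ is log-concave, with successive ratios in $[q,q^{-1}]$. Hence
\[\rho(a):=\frac q{(1-q)^2}\big[(q+q^{-1})w(a)-w(a+1)-w(a-1)\big]\ge0\,.\]
The function $\rho$ sums to $1$, and it vanishes outside the range of the neighbors, where $w$ is geometric. The convolution operator $w\mapsto\rho$ sends $\ell$ to the point mass at $0$, so $\rho*\ell=w$.
\end{proof}

For independent $L,L'\sim\ell$ one has
\begin{equation}\label{eq:LL}
\P(L-L'=j)=\theta(|j|+j_0)q^{|j|}\,,\qquad\theta=\Big(\frac{1-q}{1+q}\Big)^2\,,\quad j_0=\frac{1+q^2}{1-q^2}\,.
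\end{equation}
Summing gives the exact form of \eqref{eq:heuristic}: for $u>0$ and integers $D\ge0$,
\begin{equation}\label{eq:psi}
e^\lambda\P(L-L'=D)-\P(L-L'\ge D)=\frac{\theta q^D}{1-q}\big(\epsilon(D+j_0)-b\big)=\delta\,\chi(D-t)\,,
\end{equation}
where
\[t=\frac b\epsilon-j_0\,,\qquad\delta=\frac{\theta\epsilon q^t}{1-q}\asymp ue^{-4\beta b/u}\,,\qquad\chi(s)=sq^s\,.\]
Finally, let $\zeta,\zeta'$ be the centers at $o$ of two independent samples of $\pi$, and set
\begin{equation}\label{eq:Gamma}
\Gamma(s)=\E\chi(s+\zeta'-\zeta)=Mq^s(s-\bar s)\,,\qquad M=\E q^{\zeta'-\zeta}\,,\quad\bar s=\frac{\E[(\zeta-\zeta')q^{\zeta'-\zeta}]}M\,.
\end{equation}
These expectations are finite by Lemma~\ref{lem:tail} below. Put $\Gamma(+\infty)=0$ and $\Gamma(-\infty)=-\infty$. The function $\Gamma^*(\tau)=\max_{h\in\Z}\Gamma(h-\tau)$ is continuous, positive and $1$-periodic.

\section{Upper bound}

The goal of this section is the following bound. Its second part also records what equality would require of the gaps.

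\begin{prop}\label{prop:upper}
\textup{(a)} For every $\beta>0$ and all small $u>0$, we have $F_m(\lambda_w+u)\le C\delta$.

\textup{(b)} Let $\beta$ be smooth. There is $n_0(u)$ such that every sequence with $u\downarrow0$ and $n\ge n_0(u)$ has a subsequence along which $t\to\tau$ modulo $1$ and, for a uniform site $x$,
\[(\phi^{i+1}_x-\phi^i_x-t)_{i<m}\Longrightarrow(s_i+\xi_o^{i+1}-\xi_o^i)_{i<m}\qquad\text{in }[-\infty,\infty]^{m-1}\,.\]
Here the $\xi^i$ are independent samples of $\pi$, the random vector $(s_i)$ is independent of them and has entries in $(\Z-\tau)\cup\{\pm\infty\}$, and
\begin{equation}\label{eq:upper}
\limsup\frac{F_m(\lambda_w+u)}\delta\le\frac12\sum_{i<m}\E\Gamma(s_i)+\frac{m-1}2\,\Gamma^*(\tau)\,.
\end{equation}
\end{prop}

We remove the constraint and the reward site by site, and show that no removal lowers the partition function by much. The sharp constant then comes from identifying the law of the neighbors of a typical site.

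\subsection{Releasing the constraint at one site}

Fix the heights of all surfaces at the neighbors of $x$; they need not be ordered. Let $X_1,\ldots,X_m$ be the heights at $x$ under the independent unconstrained conditional laws, and set
\[Y_i=\one\{X_i<X_{i+1}\}+e^\lambda\one\{X_i=X_{i+1}\}\,,\qquad R_x=\E\prod_{i<m}Y_i\,.\]
Thus $R_x$ is the ratio of the one-site partition functions with and without the constraint and reward. By Observation~\ref{obs:center}, $R_x$ is the average over the centers $\zeta=(\zeta_1,\ldots,\zeta_m)$ of
\[r(\zeta)=\E\prod_{i<m}Y_i\qquad\text{with }X_i=\zeta_i+L_i\,.\]
Write $D_i=\zeta_{i+1}-\zeta_i$, $D=\max\{0,\min_iD_i\}$ and $\chi_K=\max\{\chi,-K\}$. The function $\chi_K$ is bounded and extends continuously to $[-\infty,\infty]$.

\begin{lemma}\label{lem:one-site}
Let $\beta>0$ and $0<\epsilon\le1$. If $D\ge1$, then
\begin{equation}\label{eq:expand}
\Big|r(\zeta)-1-\delta\sum_{i<m}\chi(D_i-t)\Big|\le CD^2q^{2D}\,.
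\end{equation}
Moreover, for each fixed $K>0$, as $u\downarrow0$ and uniformly in $\zeta$,
\begin{equation}\label{eq:one-site}
r(\zeta)-1\le\delta\sum_{i<m}\chi_K(D_i-t)+o(\delta)\,.
\end{equation}
\end{lemma}

\begin{proof}
Expand $\prod_i(1+(Y_i-1))$. By \eqref{eq:psi}, the linear terms have expectations $\delta\chi(D_i-t)$. Every higher term is at most a constant times the indicator of $\{X_i\ge X_{i+1},\,X_j\ge X_{j+1}\}$ for some $i<j$. If $j>i+1$ the two events are independent, and if $j=i+1$ they force $X_i\ge X_{i+2}$. In both cases \eqref{eq:LL} bounds the probability by $CD^2q^{2D}$. This proves \eqref{eq:expand}.

For small $D$ we use the relaxation instead. At $\lambda=\lambda_w$, the bijection from Observation~\ref{obs:relax} gives
\[r(\zeta)=\E\prod_i\frac{\ell(\bar X_i-\zeta_i)\,q^{\bar X_i-X_i}}{\ell(X_i-\zeta_i)}=\E\prod_iq^{2(\max\{\bar X_i,\zeta_i\}-\max\{X_i,\zeta_i\})}\,,\qquad \bar X_i=\max_{j\le i}X_j\,.\]
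Every factor is at most $1$. Let $i$ minimize $D_i$. The event $\{X_{i+1}\le\zeta_{i+1}<X_i\}$ has probability at least $cq^D$, and on it the factor of index $i+1$ is at most $q^2$. Raising $\lambda$ to $\lambda_w+u$ adds at most $C\epsilon\sum_i\P(X_i=X_{i+1})$ to $r(\zeta)$. Therefore
\begin{equation}\label{eq:smallD}
r(\zeta)-1\le-cq^D+C\epsilon(D+1)q^D\,.
\end{equation}

Choose $c_1\in(0,b/2)$ so small that \eqref{eq:smallD} gives $r(\zeta)-1\le-\frac c2q^D$ when $D\le c_1/\epsilon$ and $u$ is small. If $c_1/\epsilon<D\le0.9t$, use \eqref{eq:expand}. The term with $D_i=D$ is at most $-c'q^D$ because $\epsilon t\to b$, the other terms are at most $C\delta$, and the error is $o(q^D)$. Since $\delta=o(q^{0.9t})$, in both ranges $r(\zeta)-1\le-mK\delta$ for small $u$, and \eqref{eq:one-site} holds. If $D>0.9t$, the error in \eqref{eq:expand} is $o(\delta)$, and \eqref{eq:one-site} holds again.
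\end{proof}

\subsection{Local limits of measures with small entropy}

We need an exponential moment bound, which we obtain by the complex translation of McBryan and Spencer~\cite{MS}. Orient the edges, and let $z(s)=\sum_{k\in\Z}e^{-\beta|k|+sk}$.

\begin{lemma}\label{lem:MS}
For every finite $\Lambda$ and all real $(f_e)$ with $|f_e|<\beta$,
\[\pi_\Lambda\Big(\exp\sum_ef_e\nabla_e\varphi\Big)\le\prod_e\frac{z(f_e)}{z(0)}\,.\]
For any $\beta_0<\beta$, we have $z(s)/z(0)\le e^{C(\beta_0)s^2}$ when $|s|\le\beta_0$.
\end{lemma}

\begin{proof}
The gradient configurations form a subgroup of $\Z^E$, where $E$ is the set of edges meeting $\Lambda$. By Poisson summation, the partition function with the tilt $f$ equals $\int\prod_ez(f_e+\mathrm i\vartheta_e)\,d\vartheta$, integrated against the Haar measure on the annihilator of this subgroup. We have
\[\log z(s)=\log(1-e^{-2\beta})+2\sum_{k\ge1}\frac{e^{-\beta k}}k\cosh ks\,.\]
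Hence $z(\mathrm i\vartheta)>0$, and
\[\log\frac{|z(s+\mathrm i\vartheta)|}{z(\mathrm i\vartheta)}=2\sum_{k\ge1}\frac{e^{-\beta k}}k\cos(k\vartheta)(\cosh ks-1)\le\log\frac{z(s)}{z(0)}\,.\]
Integrating gives the first claim. The second holds because $\log z$ is even and smooth on $(-\beta,\beta)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\beta$ be smooth. Along a sequence $n\to\infty$, let $Q_n$ be laws of $m$ height functions on $\Lambda_n$ whose relative entropy with respect to $\pi_{\Lambda_n}^{\otimes m}$ is $o(n^2)$. Seen from a uniform site of prescribed parity, the $m$ gradient fields converge in law to those of $m$ independent samples of $\pi$.
\end{lemma}

\begin{proof}
Fix a surface, a coordinate direction and a grid of $k\times k$ boxes. Let $W_B$ be the sum of the gradients in that direction over the $k^2$ edges issuing from the box $B$. Summing over the signs of the $W_B$ and applying Lemma~\ref{lem:MS},
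\[\log\pi_{\Lambda_n}\Big(\exp\frac\beta{2k}\sum_{B\subset\Lambda_n}|W_B|\Big)\le C\frac{n^2}{k^2}\,.\]
By the entropy inequality, averaged over the position of the grid, $Q_n(|W_B|/k^2)\le C/k+o(1)$ for a uniformly placed box. Prescribing the parity costs a factor of at most $2+o(1)$, here and below. The case $k=1$ gives tightness and shows that limit points have integrable gradients. Letting $k\to\infty$ shows that almost all their ergodic components have slope zero.

Next let $\Delta$ be finite, and let $\Delta'$ be a box containing $\Delta$ and its neighbors. Pack $\Lambda_n$ with disjoint translates of $\Delta'$. Under $\pi_{\Lambda_n}^{\otimes m}$, the configurations on the corresponding translates of $\Delta$ are independent given all other heights. Relative entropy with respect to a product measure is superadditive. So, on average over the translates, the conditional law of $Q_n$ on a translate of $\Delta$ has relative entropy $o(1)$ with respect to the SOS kernel. By Pinsker's inequality, resampling it from that kernel changes the law on the translate of $\Delta'$ by $o(1)$ in total variation, again on average. Averaging over packings, every limit point is a gradient Gibbs measure for $m$ independent surfaces.

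A limit point is invariant under even translations. Average it with its shift by a unit vector. By (S), each of the $m$ marginals of this average is the gradient law of $\pi$. That law is extremal by (L), so it is not a nontrivial mixture of gradient Gibbs measures. This identifies the marginals before averaging. It also identifies the conditional law of each surface given the others, which is a gradient Gibbs measure as well.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $Z^{(0)}=Z_{m,n}$ and $Z^{(2)}=\cZ_n^m$. Let $Z^{(1)}$ be the partition function in which the constraint and the reward are kept only at the odd sites. Write $\E_0,\E_1$ for the expectations associated with $Z^{(0)},Z^{(1)}$. Sites of one parity are conditionally independent given the others, so
\begin{equation}\label{eq:release}
\frac{Z^{(1)}}{Z^{(0)}}=\E_0\prod_{x\text{ even}}R_x^{-1}\,,\qquad\frac{Z^{(2)}}{Z^{(1)}}=\E_1\prod_{x\text{ odd}}R_x^{-1}\,.
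\end{equation}
By \eqref{eq:one-site}, $R_x\le1+C\delta$. Hence $Z^{(0)}\le e^{C\delta n^2}Z^{(1)}$ and $Z^{(1)}\le e^{C\delta n^2}Z^{(2)}$, which proves (a).

For (b), choose $n_0(u)\ge1/u$ so that $n^{-2}\log(Z^{(0)}/Z^{(2)})$ is within $u\delta$ of $F_m$ for $n\ge n_0(u)$. As $F_m\ge0$, we get $|\log(Z^{(j)}/Z^{(2)})|\le C\delta n^2$ for $j=0,1$. Let $N_j$ be the number of rewarded contacts in system $j$. By Jensen's inequality and the bounds above applied at $2u$,
\[u\,\E_jN_j\le\log\frac{Z^{(j)}(\lambda+u)}{Z^{(j)}(\lambda)}\le C\delta(2u)\,n^2\,.\]
The relative entropy of system $j$ with respect to $\pi_{\Lambda_n}^{\otimes m}$ is $\lambda\E_jN_j-\log(Z^{(j)}/Z^{(2)})$. This is $o(n^2)$, so Lemma~\ref{lem:local} applies to both systems.

View system $0$ from a uniform even site, and system $1$ from a uniform odd site. Pass to a subsequence along which $t\to\tau$ modulo $1$ and, in each system, the gradients converge jointly with the fields $\phi^{i+1}-\phi^i-t$, taken with values in $[-\infty,\infty]$. Under $\pi$ the spatial average of the height is $0$, so the limiting gradients determine independent samples $\xi^1,\ldots,\xi^m$ of $\pi$. The limit of $\phi^{i+1}-\phi^i-t$ is then $s_i+\xi^{i+1}-\xi^i$, with $s_i$ constant in space. The joint law is invariant under even translations. Since $\pi$ is extremal, $\pi^{\otimes m}$ is mixing, and so the invariant vector $(s_i)$ is independent of $(\xi^i)$. Denote this vector by $s^{(0)}$ and $s^{(1)}$ in the two systems.

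Jensen's inequality in \eqref{eq:release}, together with $\log R\le R-1$, gives
\[\log\frac{Z^{(0)}}{Z^{(2)}}\le\sum_{x\text{ even}}\E_0[R_x-1]+\sum_{x\text{ odd}}\E_1[R_x-1]\,.\]
Now apply \eqref{eq:one-site}. The average of $\chi_K(D_i-t)$ over the centers at $x$ is a bounded continuous function of the fields whose convergence we have just arranged. Therefore
\[\limsup\frac{F_m}\delta\le\frac12\sum_{j=0,1}\sum_{i<m}\E\chi_K\big(s^{(j)}_i+\zeta'-\zeta\big)\,,\]
with $\zeta,\zeta'$ as in \eqref{eq:Gamma} and independent of $s^{(j)}$. Let $K\to\infty$, by monotone convergence, and bound $\Gamma(s_i^{(1)})$ by $\Gamma^*(\tau)$. This is \eqref{eq:upper} for a uniform even site. Exchanging the parities, passing to a further subsequence and averaging gives it for a uniform site.
\end{proof}

\section{Lower bound}

We now prove the matching bound, and then deduce Theorems~\ref{thm:main} and~\ref{thm:gaps}.

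\begin{prop}\label{prop:lower}
If $\beta$ is smooth, then as $u\downarrow0$,
\[F_m(\lambda_w+u)\ge(m-1)\,\delta\,\big(\Gamma^*(t)-o(1)\big)\,.\]
\end{prop}

We place independent surfaces at the optimal spacing and repair their crossings. A crossing made by isolated spikes is repaired by an exact one-site computation. All other crossings are repaired by running maxima, at a cost that is negligible once we know that wide spikes are much rarer than thin ones.

\subsection{The rate of two-site spikes}

\begin{lemma}\label{lem:tail}
Let $\beta$ be smooth. For all $x\sim y$ and $0<a<6\beta$,
\begin{equation}\label{eq:pair}
\pi\big(e^{a\min\{\varphi_x,\varphi_y\}}\big)<\infty\,.
\end{equation}
Consequently, the center under $\pi$ satisfies $\P(|\zeta|\ge k)\le Cq^{5k/4}$, and $\pi(|\varphi_o|\ge k)\le Cq^k$.
\end{lemma}

\begin{proof}
We first show that raising a long segment is expensive. Let $I$ be a horizontal or vertical segment with $l$ edges and endpoints $v,v'$, and set $p_k=\pi(\min_I\varphi\ge k)$.

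The sequence $p_k$ is log-concave. Indeed, in finite volume, $p_{k+1}/p_k$ is the probability of an increasing event for the surface with a floor at height $k$ on $I$. Raising the boundary condition from $0$ to $1$ increases this probability, by FKG, and turns it into $p_k/p_{k-1}$. The inequality passes to the limit.

Given $|\varphi|$, the signs of the nonzero heights under $\pi_\Lambda$ form a zero-field Ising ferromagnet with couplings $\beta\min\{|\varphi_x|,|\varphi_y|\}$, as in~\cite{LO}. By Griffiths' inequalities and (L), for $k\ge1$ and large $l$,
\[(\tanh\beta k)^l\,p_k\le\pi(\sgn\varphi_v\sgn\varphi_{v'})\le e^{-cl}\,.\]
Fix $k_0$ with $\tanh\beta k_0\ge e^{-c/4}$ and $\pi(\varphi_o\ge-k_0)\ge e^{-c/8}$. Then $p_{k_0}\le e^{-3cl/4}$, while $p_{-k_0}\ge e^{-cl/4}$ by FKG. Log-concavity gives $p_{k+1}/p_k\le e^{-cl/(4k_0)}$ for all $k\ge k_0$. Thus for every $A>0$ we have $\pi(e^{A\min_I\varphi})<\infty$ once $l$ is large.

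Now draw six edge-disjoint segments $I_1,\ldots,I_6$ with $l$ edges each, three issuing from $x$ and three from $y$, one through each edge that leaves $\{x,y\}$. Then
\[\min\{\varphi_x,\varphi_y\}\le\frac16\sum_{j=1}^6\sum_{e\in I_j}|\nabla_e\varphi|+\frac16\sum_{j=1}^6\min_{I_j}\varphi\,.\]
By Lemma~\ref{lem:MS}, summed over signs, the first term has finite exponential moments of every positive order below $6\beta$. The second has one of any prescribed positive order if $l$ is large. H\"older's inequality gives \eqref{eq:pair}.

For the last claims, write $\varphi_o=\zeta+L$. If $\zeta\ge k$ and $L=0$, then $\varphi_o\ge k$ and some neighbor of $o$ has height at least $k$. So $\ell(0)\P(\zeta\ge k)\le Ce^{-5\beta k}$ by \eqref{eq:pair}. The lower tail follows by symmetry. Finally, $\pi(\varphi_o\ge k)\le\E q^{k-\zeta}\le Cq^k$.
\end{proof}

\subsection{Repairing the crossings}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
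Let $h$ maximize $\Gamma(h-t)$, so that $h-t=O(1)$ and $\delta\asymp q^h/h$. Give surface $i$ the boundary condition $ih$, and write $\varphi^i=ih+\xi^i$. Call $x\in\Lambda_n$
\begin{itemize}
\item \emph{defective} if $\varphi_x^i\ge\varphi_x^{i+1}$ for some $i$;
\item \emph{calm} if $|\xi^i_y|\le h/10$ for all $i$ and all $y\sim x$.
\end{itemize}
A defective site has $|\xi^i_x|\ge h/2$ for some $i$, so none of its neighbors is calm.

Group the configurations according to their defective set and their values off that set. Within a group, the set $\mathcal A$ of calm defective sites is fixed, as is the set $\mathcal B$ of the other defective sites. No site of $\mathcal A$ has a defective neighbor. We compare the total weight of the group in the stack with its total unconstrained weight.

For $x\in\mathcal A$, let $P_x$ be the unconstrained probability that $x$ is defective, given its neighbors. Since $\prod_iY_i=1$ at a non-defective site, $x$ contributes the factor $(P_x+R_x-1)/P_x$ to the ratio of the two weights.

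On $\mathcal B$ we use the bijection behind \eqref{eq:relax2}, under which a tuple is defective exactly when its running maximum has a contact. Put $G_x=\sum_ig^i_x$. Lifting a single height by one costs at most a factor $q$, and $u>0$. Hence the weight of $\mathcal B$ in the stack is at least the sum, over defective values on $\mathcal B$, of the unconstrained weight times $\prod_{x\in\mathcal B}q^{2G_x}$. Summing over the groups,
\[\frac{Z_{m,n}}{\cZ_n^m}\ge\E\Big[\prod_{x\in\mathcal A}\Big(1+\frac{R_x-1}{P_x}\Big)\prod_{x\in\mathcal B}q^{2G_x}\Big]\,,\]
where the $\xi^i$ are independent with law $\pi_{\Lambda_n}$. Apply Jensen's inequality and let $n\to\infty$. The first resulting integrand is bounded for fixed $u$, and the second is uniformly integrable because $\beta$ is smooth. By (L),
\begin{equation}\label{eq:jensen}
F_m\ge\E\Big[\one\{o\text{ calm}\}\,P_o\log\Big(1+\frac{R_o-1}{P_o}\Big)\Big]-8\beta\,\E\big[G_o\one\{o\text{ not calm}\}\big]\,,
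\end{equation}
where now the $\xi^i$ are independent with law $\pi$.

\emph{The first term.} Let $\zeta^i$ be the center of $\xi^i$ at $o$, so that $D_i=h+\zeta^{i+1}-\zeta^i$. If $o$ is calm, then $D_i\in[0.8h,1.2h]$. By \eqref{eq:expand},
\begin{equation}\label{eq:calm}
r(\zeta)-1=\delta\sum_{i<m}\chi(D_i-t)+O(q^{1.5h})\,.
\end{equation}
This is $O(\max_iq^{D_i})$, by \eqref{eq:psi}. On the other hand, by \eqref{eq:LL}, the probability that $o$ is defective given the centers is at least $ch\max_iq^{D_i}$. Averaging over the centers gives $|R_o-1|\le CP_o/h$. Using $\log(1+y)\ge y-y^2$ for small $|y|$, on the calm event
\[P_o\log\Big(1+\frac{R_o-1}{P_o}\Big)\ge R_o-1-\frac Ch|R_o-1|\,.\]
By Lemma~\ref{lem:tail}, the variables $\chi(D_i-t)$ are bounded in $L^{6/5}$ uniformly in $u$, and $o$ is calm with probability $1-o(1)$. So \eqref{eq:calm} and H\"older's inequality show that the first term of \eqref{eq:jensen} is at least $(m-1)\delta\,\Gamma(h-t)-o(\delta)$.

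\emph{The second term.} Let $\gamma=\log(1/q)$, $a=0.99\gamma$ and $a'=\gamma/8$. We have
\[G_o\le C\sum_{i<j}e^{a(\xi^i_o-\xi^j_o-h)}\,,\qquad\one\{o\text{ not calm}\}\le\sum_k\sum_{y\sim o}e^{a'(|\xi^k_y|-h/10)}\,.\]
For one sample $\xi$ of $\pi$ and $y\sim o$, Observation~\ref{obs:center} and H\"older's inequality give
\[\E e^{\pm a\xi_o+a'|\xi_y|}=\E e^{\pm aL}\;\E e^{\pm a\zeta+a'|\xi_y|}\le C\big(\E e^{\frac65a|\zeta|}\big)^{5/6}\big(\E e^{6a'|\xi_y|}\big)^{1/6}\,.\]
This is finite by Lemma~\ref{lem:tail}, since $\frac65a<\frac54\gamma$ and $6a'<\gamma$. By the independence of the surfaces, the second term of \eqref{eq:jensen} is $O(e^{-(a+a'/10)h})=O(q^{1.0025h})=o(\delta)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorems~\ref{thm:main} and~\ref{thm:gaps}}}]
We saw after Observation~\ref{obs:relax} that $F_m=0$ for $\lambda\le\lambda_w$. Proposition~\ref{prop:lower} and monotonicity in $\lambda$ give $F_m>0$ for $\lambda>\lambda_w$.

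Along any subsequence as in Proposition~\ref{prop:upper}(b), the right side of \eqref{eq:upper} is at most $(m-1)\Gamma^*(\tau)$. Proposition~\ref{prop:lower} gives the reverse bound. Hence
\[F_m(\lambda_w+u)\sim(m-1)\,\delta\,\Gamma^*(t)=(m-1)\frac{\theta M\epsilon}{1-q}\max_{h\in\Z}(h-t-\bar s)q^h\,.\]
Since $t+\bar s=b/u-b/2-j_0+\bar s+O(u)$, Theorem~\ref{thm:main} follows with
\[a_*=\frac{\theta M}{1-q}\,,\qquad c_*=\bar s-j_0-\frac b2\,.\]

Equality in \eqref{eq:upper} forces $\Gamma(s_i)=\Gamma^*(\tau)>0$ almost surely, for every $i$. In particular each $s_i$ is finite, which gives the tightness in Theorem~\ref{thm:gaps}. For real $y$, we have $(h+1-y)q^{h+1}>(h-y)q^h$ exactly when $h<y+b$. So $\lceil y+b\rceil$ is the unique maximizer of $(h-y)q^h$ unless $y+b\in\Z$. Under the additional assumption of Theorem~\ref{thm:gaps}, this gives $s_i=\lim(h_u^*-t)$ along every such subsequence, and the stated convergence follows.
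\end{proof}

\section{Unequal tensions and higher dimensions}

\subsection{Two surfaces of unequal tensions}

The leftover repulsion now has the decay rate of the stiffer surface. Let $q'=e^{-4\beta'}<q$.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:unequal}}}]
By the symmetry $\phi\mapsto-\phi$, we may take the lower surface to have parameter $\beta'$. The relaxation leaves the lowest surface untouched, so Observation~\ref{obs:relax} still holds. As before, it gives $F_{\beta,\beta'}=0$ for $\lambda\le\lambda_w$.

\emph{Upper bound.} A variable with law $\ell$ is the difference of two independent geometric variables. By Observation~\ref{obs:center}, given the neighbors, $X_1-X_2$ therefore has the law of $G'+G-D$. Here the three variables are independent, $D$ is integer valued, $\P(G\ge j)=q^j$ and $\P(G'\ge j)=(q')^j$ for $j\ge0$. Given $D<0$, the mean of $Y_1-1$ is $-1$. Given $D\ge0$, conditioning on $G'$ shows that it is
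\[\epsilon\,\E\big[q^{D-G'};\,G'\le D\big]-(q')^{D+1}\le C\epsilon q^D-(q')^{D+1}\,.\]
The right side is positive only if $q^D\le C\epsilon^{\beta/(\beta'-\beta)}$. Thus $R_x\le1+C\epsilon^{\beta'/(\beta'-\beta)}$ for all values of the neighbors, and \eqref{eq:release} gives $F_{\beta,\beta'}\le Cu^{\beta'/(\beta'-\beta)}$ for small $u$.

\emph{Lower bound.} Let $\xi'$ and $\xi$ be independent infinite-volume samples at $\beta'$ and $\beta$. Use the boundary conditions $0$ and $h$ in \eqref{eq:relax} and apply Jensen's inequality. For an edge $e$ at $o$,
\[F_{\beta,\beta'}\ge u\,\P(\xi'_o-\xi_o\ge h)-4\beta\,\E(\xi'_e-\xi_e-h)^+\,.\]
The probability is at least $cq^h$, by Observation~\ref{obs:center} and symmetry. Fix $a$ with $4\beta<a\le4\beta'$ and $a<6\beta$. Lemma~\ref{lem:tail} at $\beta'$ gives $\E(\xi'_e-j)^+\le Ce^{-aj}$ for all $j\in\Z$. Also $-\xi_e$ is the minimum of $-\xi$ over two adjacent sites, so $\E e^{-a\xi_e}<\infty$ by \eqref{eq:pair}. Therefore
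\[F_{\beta,\beta'}\ge cu\,e^{-4\beta h}-Ce^{-ah}\,.\]
Optimizing over $h$ gives $F_{\beta,\beta'}\ge cu^{a/(a-4\beta)}>0$ for small $u$. If $\beta'<\frac32\beta$, we may take $a=4\beta'$.
\end{proof}

\subsection{Higher dimensions}

Define the model over $\{1,\ldots,n\}^d$ in the same way, with $n^{-d}$ in the definition of $F_m$. Set $q=e^{-2d\beta}$, $b=q/(1-q)$ and $\lambda_w=-\log(1-q)$.

\begin{theorem}\label{thm:highd}
Let $d\ge3$, $\beta>0$ and $m\ge2$. Then $F_m(\lambda)=0$ if and only if $\lambda\le\lambda_w$, and $F_m(\lambda_w+u)\asymp ue^{-2d\beta b/u}$ as $u\downarrow0$.
\end{theorem}

\begin{proof}
Observations~\ref{obs:relax} and~\ref{obs:center}, Lemmas~\ref{lem:one-site} and~\ref{lem:MS}, and Proposition~\ref{prop:upper}(a) hold with the same proofs, with the degree $4$ replaced by $2d$.

We replace Lemma~\ref{lem:tail} by a bound that is uniform in the volume. Given $x\sim y$, draw the $4d-2$ edge-disjoint axis-parallel segments with $l$ edges that leave $\{x,y\}$. For a finitely supported $\varphi$, the height at the start of such a segment $I$ equals the average of $\varphi$ on $I$ plus $\sum_{e\in I}f_e\nabla_e\varphi$, where $|f_e|\le1$. The average equals $\sum_ef'_e\nabla_e\varphi$, where $f'$ is the gradient of the Green potential of the uniform measure on $I$. Since the Green function of $\Z^d$ tends to zero at infinity, $\|f'\|_2\to0$ as $l\to\infty$.

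Average over the segments. For $0<a<(4d-2)\beta$ and large $l$, this writes $\frac a2(\varphi_x+\varphi_y)$ as $\sum_ef''_e\nabla_e\varphi$ with $\|f''\|_\infty<\beta$ and $\|f''\|_2<\infty$. By Lemma~\ref{lem:MS},
\[\sup_\Lambda\,\sup_{x\sim y}\,\pi_\Lambda\big(e^{a\min\{\varphi_x,\varphi_y\}}\big)<\infty\,.\]
As $4d-2>\frac54\cdot2d$, the two tail bounds of Lemma~\ref{lem:tail} hold under $\pi_\Lambda$, uniformly in $\Lambda$ and in the site. In particular second moments are bounded, so $F_m\ge0$ as before.

The estimates of the two terms of \eqref{eq:jensen} used only these tail bounds and $h-t=O(1)$. They therefore apply at every site $x$ in finite volume, with uniform errors, and with $\Gamma$ replaced by the function $\Gamma_{n,x}$ that \eqref{eq:Gamma} assigns to the center at $x$ under $\pi_{\Lambda_n}$. Its parameters satisfy $M\ge1$, by Jensen's inequality, and $|\bar s|\le C_0$ uniformly. With $h=\lceil t+C_0+1\rceil$ we get $\Gamma_{n,x}(h-t)\ge q^{C_0+2}$, and hence $F_m\ge c\delta$ for small $u$.
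\end{proof}

\end{document}
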